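# Beating factor 2 for metric TSP takes between $n^{5/4}$ and $n^{3/2}$ distance queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Counting single-linkage clusters estimates the minimum spanning tree weight of an $n$-point metric with $\tilde O(n)$ distance queries, and hence the optimal tour length within a factor $2+\varepsilon$. We prove that this ratio is optimal in near-linear time: every fixed ratio below 2 requires $n^{5/4-o(1)}$ queries. We also achieve a fixed ratio below 2 in $\tilde O(n^{3/2})$ time on all metrics. The previous upper bound was $O(n^{2-c})$ for an unspecified constant $c>0$.

## 1. Introduction

An algorithm may query distances in an $n$-point metric $(V,d)$. Let $M$ be the weight of a minimum spanning tree (MST), and let $\tau$ be the length of a shortest tour. A *$c$-estimate* is a number that lies in $[\tau,c\tau]$ with probability at least $2/3$.

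The basic tool in this area is to count the components of threshold graphs, that is, the single-linkage clusters [CRT]. With $\tilde O(n)$ queries, it estimates $M$ (Czumaj and Sohler [CS]) and the total cost of the single-linkage hierarchy (Peng, Sohler and Xu [PSX]). Since $M\le\tau\le2M$, it also gives a $(2+\varepsilon)$-estimate of $\tau$. Cluster counts cannot do better, because a path and a cycle have the same counts. The cost of beating 2 has been a central question in the area (Problem 71 on sublinear.info).

**Previous results.**

- Azarmehr and Behnezhad [AB] recently gave the first subquadratic $(2-\delta)$-estimate for general metrics. It uses $O(n^{2-c})$ queries for some $c>0$.
- Chen, Khanna and Tan [CKT] achieved $\tilde O(n^{3/2})$ queries if an MST is supplied, or if distances are integers and the unit edges span.
- For graphic metrics and $\{1,2\}$-metrics, $\tilde O(n)$ queries suffice [CKK, BRRS].
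- Ratios sufficiently close to 1 need $\Omega(n^2)$ queries [CKK]. To our knowledge, no superlinear lower bound was known for ratios close to 2.

**Theorem 1.** There is an absolute constant $\delta_0>0$ such that a $(2-\delta_0)$-estimate can be computed, for every metric, with $\tilde O(n^{3/2})$ queries and time.

**Theorem 2.** For all fixed $\varepsilon,\beta>0$, computing a $(2-\varepsilon)$-estimate requires $\Omega(n^{5/4-\beta})$ queries. This holds even if all distances lie in $\{\zeta,1,2\}$, for a constant $\zeta=\zeta(\varepsilon,\beta)>0$.

We do not close the gap between the two exponents, and our $\delta_0$ is very small.

The algorithm first examines how single-linkage clusters merge. Either this decides the instance, or the merges are essentially unambiguous. In the second case it measures dead ends, which a tour must traverse twice. Only one step, a matching estimate among clusters, takes superlinear time. The lower bound hides such a matching. Sections 2–5 prove Theorem 1, and Section 6 proves Theorem 2.

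## 2. Setup for the algorithm

Call an instance *short* if $\tau\le(1+\delta)M$ and *long* if $\tau\ge(2-\delta)M$. By [CS], in $\tilde O(n)$ time we obtain $\hat M\in[M,(1+\delta/10)M]$ with probability $0.99$.

It suffices to distinguish short instances from long ones. On the answer "short" we output $(2-\delta)\hat M$, and on the answer "long" we output $2\hat M$. This is a $(2-\delta/2)$-estimate on every instance.

Fix a small constant $\eta$ with $1/\eta$ an integer, and put
$$W=\eta^{-1/\eta},\qquad \gamma=(4W)^{-2},\qquad P=\lceil\log^5n\rceil .$$
We take $\delta$ sufficiently small in terms of $\eta$, and $n$ sufficiently large. Constants in $O(\eta)$ are absolute. A quantity is *negligible*, written $\mathrm{negl}$, if it is at most $(C\sqrt\delta+o(1))M$, where $C$ depends only on $\eta$. Fix a root $o\in V$.

### Windows and nets

Draw $U$ uniformly from $[0,1)$ and put $s_j=\hat Mn^{-2}W^{j+U}$. Each $j\ge0$ with $s_j\le\hat M$ is a *window*. There are $O(\log n)$ windows. Within one window we write
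$$s=s_j,\qquad \rho=s/\log n,\qquad a=s/\eta,\qquad b=\eta^2Ws .$$

Each window has an implicit net, obtained by inverse-density sampling as in [MRTV].

**Lemma 3.** We can give access to a set $N\subseteq V$ such that, with high probability:

1. Every point is within $\rho$ of $N$, and $|N|=O(M\log^3n/s)$.
2. Membership of $v$ can be decided in time $c(v)$, where $\sum_vc(v)=\tilde O(n|N|)$.
3. In time $\tilde O(nk)$ we can list $k$ net points of any given ball, or all of them if there are fewer.
4. In expected time $\tilde O(n)$ we can sample a uniform net point, or estimate $|N|$ to any inverse-polylogarithmic relative error.

*Proof.* Put $r=\rho/\log_2 n$ and $n_v=|B(v,r)|$. When $v$ is first considered, estimate $n_v$ within a factor 2 by sampling, in time $\tilde O(n/n_v)$. Call the estimate $\hat n_v$. Include $v$ independently with probability $p_v=\min(1,C\log n/\hat n_v)$. Thus $c(v)=\tilde O(np_v)$.

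For each $v$, some $i\le\log_2n$ has $|B(v,(i+1)r)|\le2|B(v,ir)|$. Then $\sum_{u\in B(v,ir)}1/n_u\ge1/2$, so this ball meets $N$ with high probability. Cutting a tour partitions $V$ into at most $1+2M/r$ sets of diameter at most $r$. Hence $\sum_v1/n_v\le1+2M/r$, which gives (1).

By Chernoff bounds, $\sum_{v\in Y}p_v\le2|N\cap Y|+O(\log n)$ for every prefix $Y$, in index order, of every ball. This gives (2) and (3). Rejection sampling from $V$ gives (4). ∎

By (1), the sum over windows of $s|N|/P$ is $o(M)$. So **errors of $O(|N|/P)$ in any count below are negligible.**

### Clusters and a spanning tree

Let $\pi$ map each point to a nearest net point of the current window. A pair $uv$ of $V$ *belongs* to a graph on $N$ if $\pi u=\pi v$ or if $\pi u$ and $\pi v$ are adjacent.

The *thresholds* of a window are the numbers $t=s(1+\gamma)^i\le Ws/2$ with $i\ge0$. All but the last are *levels*. Write $t^+=(1+\gamma)t$. Let $G_t$ join net points at distance at most $t$. Its components are the *$t$-clusters*, and $c_t$ is their number.

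A pair belongs to $G_t$ if its length is at most $t-2\rho$, and only if its length is at most $t+2\rho$. So these sets of pairs increase with $t$, also across windows.

For the analysis, order all pairs by the first $G_t$ to which they belong, putting pairs that belong to none last and breaking ties by length. Let $T$ be the tree that Kruskal's algorithm builds in this order. If $e$ precedes $f$, then $d(e)\le(1+o(1))d(f)$. Hence $d(T)=(1+o(1))M$. The $\pi$-preimage of each cluster spans a subtree of $T$.

The next lemma is a form of the "dominated shortening" of [AB], which is dual to the cover advantage of [CKT].

**Lemma 4.** In a long instance, the edges of $T$ can be marked *good* or *bad* so that the bad edges have total length at most $2\sqrt\delta M$ and, for all $u,v$,
$$d(u,v)\ge(1-\sqrt\delta)\cdot(\text{good length of the tree path from $u$ to $v$}).\tag{1}$$

*Proof.* Maximize $\lambda=\sum_{e\in T}y_e$ over $y\ge0$, subject to every tree path from $u$ to $v$ having $y$-length at most $d(u,v)$. By duality there is a vector $x\ge0$ on pairs, of cost $\lambda$, with mass at least 1 across every fundamental cut of $T$.

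The vector $\frac13\mathbf 1_T+\frac23x$ has mass at least 1 across every cut containing an odd number of tree edges. By the Edmonds–Johnson theorem [EJ], $T$ can be made Eulerian by adding edges of at most this vector's cost. So $\tau\le\frac43d(T)+\frac23\lambda$, and therefore $d(T)-\lambda\le2\delta M$. Note that $y_e\le d(e)$. Call $e$ bad if $y_e<(1-\sqrt\delta)d(e)$. ∎

## 3. Merge graphs

For a level $t$, the *merge graph* $\Gamma_t$ has the $t$-clusters as vertices. Two are adjacent if an edge of $G_{t^+}$ joins them. The graph $\Gamma_t$ has $c_{t^+}$ components. The edges of $T$ that belong to $G_{t^+}$ but not to $G_t$ form a spanning forest $F_t$ of $\Gamma_t$.

The set of all $G_{t^+}$-edges between two adjacent clusters is a *cable*. It is *thin* if its ends in each of the two clusters have diameter at most $\sqrt\gamma\,t$.

A cluster is *small* if it has at most $P$ net points. It is *simple* if it is small, has at most two neighbors, these neighbors are small, and its cables are thin. Let $V_t^i$ be the set of clusters within distance $i$ in $\Gamma_t$ of a non-simple cluster.

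Write $\nu$ for the matching number, and define, summing over all levels of all windows,
$$\alpha_t=\sum_{K\text{ simple}}(2-\deg K)-2c_{t^+},$$
$$\alpha=\sum_t t\,\alpha_t,\qquad \mu=\sum_t t\,\nu(\Gamma_t[V_t^2]),\qquad \chi=\sum_t t\,|V_t^1| .$$

In a short instance, let $\Pi$ be an optimal tour with one edge removed. Define $x_t\ge0$ so that exactly $c_t-1+x_t$ edges of $\Pi$ do not belong to $G_t$.

**Lemma 5.** In a short instance, with probability $0.99$, the sum $\sum_t t\,x_t$ over all thresholds is negligible. In that event $\alpha\le\mathrm{negl}$ and $\chi\le4\mu+\mathrm{negl}$.

*Proof.* Put $\epsilon=2/\log n$. We have $x_t\le f(t)$, where
$$f(t)=\#\{e\in\Pi:d(e)>(1-\epsilon)t\}-\#\{e\in\mathrm{MST}:d(e)>(1+\epsilon)t\}.$$
The function $f$ is nonnegative and $\int_0^\infty f\le(\delta+o(1))M$. For fixed $i$, the expected sum of $tf(t)$ over the $i$-th thresholds of all windows is at most $\int f/\ln W$. Markov's inequality gives the first claim.

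Cut $\Pi$ at the edges not belonging to $G_t$. This gives $c_t+x_t$ segments, each inside one cluster. Exactly $x_t$ of them are *repeats*, meaning that an earlier segment lies in the same cluster. Delete the repeats, and break the remaining sequence at edges not belonging to $G_{t^+}$. This covers $\Gamma_t$ by at most $c_{t^+}+y$ disjoint paths, where $y=x_t+x_{t^+}$. Hence $\alpha_t\le2y$.

At most $2y$ of these paths lie in components that contain more than one path. Isolated members of $V_t^1$ are not small. So all but $2y+|N|/P$ members of $V_t^1$ have an incident path edge. These edges lie inside $V_t^2$, and at least half of them form a matching. Thus $|V_t^1|\le4\nu(\Gamma_t[V_t^2])+2y+|N|/P$. ∎

**Lemma 6.** In a long instance there are sets $Z_t$ of clusters, with $\sum_t t|Z_t|$ negligible, such that every edge of $\Gamma_t$ outside $F_t$ has an end in $Z_t$. Moreover, $\mu\le10\alpha+\mathrm{negl}$.

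*Proof.* Put a cluster in $Z_t$ if

- (i) it is not small, or
- (ii) it is incident to a bad edge of $F_t$, or
- (iii) its subtree of $T$ contains a path of length $\sqrt\gamma\,t/2$, at least half of which is bad. The path may end inside an edge.

Types (i) and (ii) contribute negligibly. For type (iii), split the levels into $O(1/\gamma)$ classes, within each of which levels differ by factors of at least 100. Fix a class, and choose one witnessing path for each cluster.

Let $Q$ be a witness at level $t$. At a lower level $t'$, it meets at most $1+\#\{e\subseteq Q:d(e)>t'/2\}$ cluster subtrees. So lower witnesses cover at most
$$\frac{\sqrt\gamma}{2}\sum_{t'<t}t'\bigl(1+\#\{e\subseteq Q:d(e)>t'/2\}\bigr)\le\frac{\sqrt\gamma}{2}\Bigl(\frac t{99}+3|Q|\Bigr)\le\frac{|Q|}4$$
of its length $|Q|$. Witnesses at one level are disjoint. Thus every witness has bad length at least $\sqrt\gamma\,t/8$ of its own, and type (iii) is negligible too.

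Now fix $t$ and write $Z=Z_t$, $F=F_t$. We use two consequences of (1).

First, suppose $KK'\in\Gamma_t\setminus F$ and $K\notin Z$. The $F$-path from $K$ to $K'$ has at least two edges, and by (1) at most one is good. The first is good, so all the others are bad. Hence $K'\in Z$, and $K$ has an $F$-neighbor in $Z$.

Second, suppose $KK'\in F$ and $K,K'\notin Z$. Let $u'v'$ be the corresponding tree edge, which is good, and let $uv$ be in the cable. By (1), the tree paths from $u$ to $u'$ and from $v$ to $v'$ have good length at most $2\gamma t$. By (iii), each is shorter than $\sqrt\gamma\,t/2$. So the cable is thin.

Consequently, a cluster outside $Z$ with no $F$-neighbor in $Z$ has the same neighbors in $\Gamma_t$ as in $F$. It is simple if it has at most two of them.

Call a cluster a *satellite* if it is a leaf of $F$ outside $Z$ whose $F$-neighbor is in $Z$. All $\Gamma_t$-neighbors of a satellite lie in $Z$. Delete the satellites from $F$ to obtain a forest $F'$, which still has $c_{t^+}$ components. Vertices of $F'$ outside $Z$ that have degree at most 1 are simple, with the same degree in $\Gamma_t$. Therefore
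$$E:=\sum_{K\in F'}(\deg_{F'}K-2)_+=\sum_{K\in F'}(2-\deg_{F'}K)_+-2c_{t^+}\le\alpha_t+2|Z| .$$

Let $Z'$ consist of $Z$ and the vertices of $F'$-degree at least 3, so $|Z'|\le|Z|+E$. A vertex of $F'$ at distance at least 4 from $Z'$ is not in $V_t^2$. Satellites are pairwise nonadjacent. So the vertices within $F'$-distance 3 of $Z'$ cover all edges of $\Gamma_t[V_t^2]$. Their number is at most
$$|Z'|+3(2|Z'|+E)\le10\alpha_t+27|Z|.$$
Multiply by $t$ and sum. ∎

## 4. Dead ends

Put $\kappa=\eta/W$. **In this section we assume $\chi\le2\kappa M$.** For short instances we also assume the event of Lemma 5.

For each window, define a graph $H$ on $N$ with edge lengths $d$. It consists of $G_s$ and, for each level $t$, the cables whose two clusters are not both in $V_t^1$. Both clusters of such a cable are simple. In particular, each end of the cable has diameter at most $s/8$.

**Lemma 7.** Consider the edges of $T$ in a long instance, or of the optimal tour in a short instance. Call an edge *missing* in a window if it does not belong to $H$. Then
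$$\sum_{\text{windows}}b\cdot\#\{\text{missing edges}\}=O(\eta M).$$

*Proof.* An edge $e$ that does not belong to the last $G_t$ of a window has length at least $Ws/3$. Summed over such windows, it contributes $O(\eta^2d(e))$.

Every other missing edge belongs to $G_{t^+}$ but not to $G_t$, for some level $t$. In $T$, these edges form a forest on $V_t^1$. In $\Pi$, each leads into a repeat or into a cluster of $V_t^1$. So there are at most $|V_t^1|$ or $|V_t^1|+x_t$ of them, respectively. Since $b\le Wt$, they contribute at most $W\chi+\mathrm{negl}$.

The tour edge outside $\Pi$ has length at most $\delta M$, so it contributes negligibly. ∎

A *height* of a window is one of $a,2a,\dots,b$. For $x\in N$, its *gate* is the ball $\Omega=\{y:d_H(x,y)\le5s\}$, which is connected in $H$. A set $S\subseteq N$ is an *$h$-region* if, for some *center* $x$:

- $S$ is a component of $H-\Omega$, has a neighbor in $\Omega$, and does not contain $\pi o$;
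- $h-2s\le\max_{u\in S}d(x,u)\le2\eta Ws$;
- $|S|\le P$ and $|\{y:d_H(x,y)\le10s\}|\le P$.

For each window and height $h$, take any maximal family of pairwise disjoint, inclusion-minimal $h$-regions. Give each chosen region weight $a$, and let $\Lambda$ be the total weight.

**Lemma 8.** In a short instance, $\Lambda\le(\frac12+O(\eta))M$.

*Proof.* Discard every region that contains the $\pi$-image of an end of a missing tour edge. Regions of one height are disjoint, so by Lemma 7 this loses weight $O(\eta M)$.

Write the tour as $v_0=o,v_1,\dots,v_n=o$. For a remaining region $S$, start at the tour position of its point farthest from its center. Move in both directions until the image under $\pi$ first leaves $S$. This gives an interval $[l,r]$ whose interior maps into $S$ and whose ends map into the gate.

*Crossing intervals have nearby centers.* Suppose two intervals of one window satisfy $l<l'<r<r'$. Then $\Omega'$ meets $S$, and $\Omega$ meets $S'$. If the gates were disjoint, connectivity would give $\Omega'\subseteq S$ and $\Omega\subseteq S'$. No edge of $H$, and hence no tour edge, would leave $S\cup S'$. This is impossible because $\pi o\notin S\cup S'$. So the gates meet, and the centers are within $10s$.

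We now shorten a sequence $p_0,\dots,p_n$, initially the tour, by processing the windows in increasing order. Before a window is processed we maintain $d(p_i,v_i)\le3\eta s$.

Call the components of the union of the window's open intervals *blocks*. Fix a block formed by $k$ intervals.

*The block has length at least $(2-O(\eta))ak$.* Consider the graph on $V$ formed by all pairs that belong to $H$, with lengths $d$. Let $\phi$ be the distance in this graph from the set consisting of $o$ and the ends of missing tour edges. Put $f_i=\phi(p_i)$.

All pairs of length at most $s/2$ belong to $H$, as do the tour edges in the block. So inside the block,
$$|f_i-f_{i+1}|\le(1+24\eta)\,d(p_i,p_{i+1}).\tag{2}$$
Indeed, this is immediate if $d(p_i,p_{i+1})\le s/2$. Otherwise, routing through $v_i$ and $v_{i+1}$ adds at most $12\eta s$.

On points that map into the gate of $x$, the function $\phi$ is within $6s$ of $\phi(x)$. Any path from the source set into the region passes through such a point. So on the interval of an $h$-region, the maximum of $f$ exceeds both end values by at least $h-21s\ge(1-21\eta)h$.

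For each real $y$, consider the maximal runs of $\{i:f_i>y\}$ that avoid the ends of the block. Assign each run to its leftmost maximum. Let $\lambda_i$ be the measure of the set of $y$ for which a run is assigned to $i$. Each run gives two crossings of $y$, so the variation of $f$ on the block is at least $2\sum_i\lambda_i$.

The leftmost maximum $i$ of the interval of an $h$-region has $\lambda_i\ge(1-21\eta)h$. If $q$ intervals share this position, their heights are distinct, so one height is at least $qa$. Therefore $\sum_i\lambda_i\ge(1-21\eta)ak$. Now apply (2).

*The block can be shortened to $O(\eta ak)$.* Take a minimal cover of the block by its open intervals. Consecutive intervals of this cover cross. Replace each interior $p_i$ by the center of the first covering interval that contains $i$. The new length is $O(sk)=O(\eta ak)$. Every changed point is within $2\eta Ws+\rho\le3\eta Ws$ of $v_i$, so the invariant holds for the next window.

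Summing the savings over all blocks and windows gives $\tau\ge(2-O(\eta))(\Lambda-O(\eta M))$. ∎

**Lemma 9.** In a long instance, with probability $0.99$, $\Lambda\ge(1-O(\eta))M$.

*Proof.* Root $T$ at $o$, and view its edges as segments. The *tree height* of a point is its largest tree distance to a descendant. Let $\ell(h)$ count the edge-interior points of tree height $h$. Apart from finitely many values of $h$, which $U$ avoids almost surely, $\ell$ is nonincreasing. Also $\ell\le n$ and $\int\ell=d(T)$.

For each window and each of its heights $h$, take all points $z$ of tree height $h+a$, with weight $a$ each. Their total weight is at least $\sum_{\text{windows}}\int_{2a}^b\ell$. A fixed number in $[Mn^{-3/2},2M]$ misses all the intervals $[2a,b]$ with probability $\ln(2\eta^{-3})/\ln W=O(\eta)$. So with probability $0.99$ the total weight is at least $(1-O(\eta))M$.

The *branch* of $z$ consists of the edge through $z$ and all edges below it. Branches of one height are edge-disjoint. We discard points in three steps.

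1. Discard $z$ if its branch has a missing edge, or if the edge through $z$ is longer than $\eta Ws$. One edge removes weight at most $b$ per window. By Lemma 7 and a geometric sum, we lose $O(\eta M)$. The remaining branches have depth at most $\frac32\eta Ws$.
2. Discard $z$ if its branch has a descending path of bad length more than $s$. Remaining branches of lower windows meet this path only in a final segment of length $\frac32\eta s$. So, for each fixed value of $h/a$, every discarded point has bad length $s/2$ of its own. The loss is negligible.
3. Discard $z$ if more than $P$ net points lie below it. The loss is negligible.

For a remaining $z$, let $u$ be a deepest leaf below it. Let $x$ be the first vertex above $u$ with $d_T(u,x)\ge h$, and let $y$ be the child of $x$ toward $u$. Let $D$ consist of $y$ and its descendants.

The vertex $y$ lies at least $a$ below $z$. By (1), the sets $D$ of one height are at least $a/2$ apart. At level $t$, the graph $H$ contains at most $2|Z_t|$ cables outside $F_t$, by Lemma 6. Each touches at most two sets $D$ per height. Discard those as well, at negligible loss.

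We show that every remaining $D$ contains an $h$-region with center $\pi x$. We use two facts.

- **(A)** If $v\in D$ is within $s$ of a point outside $D$, then $d_T(v,x)\le3s$. This follows from (1) and step 2.
- **(B)** If $v\in D\cup\{x\}$ and $d_T(v,x)\le3s$, then $d_H(\pi v,\pi x)\le4s$. To see this, split the tree path into $O(1)$ pieces, each a single edge or of length at most $s/2$. The ends of each piece form a pair that belongs to $H$, and applying $\pi$ adds $o(s)$.

Let $\Omega$ be the gate of $\pi x$. Consider an edge $vv'$ of $H$ with $v\in D\setminus\Omega$ and $v'\notin D$. By (A) and (B), $v$ is more than $s$ from every point outside $D$. So $vv'$ lies in a cable, and this cable contains the image of a tree edge $ww'$ with $d(v,w),d(v',w')\le s/4$. Then $w\in D$, so $w'\in D\cup\{x\}$. By (A), $d_T(w',x)\le3s$. By (B), $v'\in\Omega$.

We have $\pi u\in D$ by (A), and $d(\pi u,\pi x)\ge h-2s$ by (1). Hence the component $S$ of $\pi u$ in $H-\Omega$ lies in $D$. It satisfies the radius and size bounds. The image of the tree path from $u$ to $x$ joins it to $\Omega$. It avoids $\pi o$, since its points are more than $s$ from $o\notin D$.

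It remains to bound the number of net points within $10s$ of $\pi x$. If $d(x,y)\le a/2$, they all lie below $z$, by (1). Otherwise the image of $xy$ lies in a cable of $H$ at a level $t>10s$, and they all lie in one small cluster. In both cases there are at most $P$. So $S$ is an $h$-region.

Each such $S$ contains a minimal $h$-region, and therefore meets a member of the chosen family. No member $S'$ meets two of them. Indeed, its gate has diameter at most $10s$ and so misses one of the two. That one would be a proper subset of $S'$, contradicting minimality. So $\Lambda$ is at least the remaining weight. ∎

## 5. Estimating the statistics

We use two published bounds on the standard recursive oracles for random greedy algorithms. These oracles examine neighbors in increasing order of random rank and stop at the first selected one.

- **Independent sets [YYI].** In a graph of maximum degree $\Delta$, the expected number of calls, averaged over start vertices, is $O(\Delta+1)$.
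- **Matchings [B, Section 3].** Run the oracle for "is $v$ matched?" separately from every vertex $v$ of an $n$-vertex graph. For each fixed edge, the expected total number of calls on that edge is $O(\log n)$.

**Lemma 10.** With high probability, we can estimate $\alpha$, $\chi$ and $\Lambda$ to within $o(M)$ in expected time $\tilde O(n)$. In expected time $\tilde O(n^{3/2})$, we can compute $\hat\mu$ with $\mu-o(M)\le\hat\mu\le110\mu+o(M)$.

*Proof.* Let each cluster or region be *owned* by its point of least index. Suppose each net point owns polylogarithmically many objects of some kind. Then polylogarithmically many random net points estimate their number to within $|N|/P$.

By Lemma 3, a truncated search finds the cluster of a net point, or shows that it is not small, in time $\tilde O(n)$. In the same time we can test simplicity and membership in $V_t^1$ or $V_t^2$, and list the edges of $H$ that lie in cables at that point. This handles $\alpha$ and $\chi$.

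To list the regions containing a point, grow a connected set of $P+1$ vertices of $H$ around it, or take its whole component if that is smaller. The gate of any such region meets this set at some $y$. The center then lies in the $H$-ball of radius $5s$ around $y$, and that ball has at most $P$ points. So there are $O(P^2)$ centers to try. The intersection graph of minimal $h$-regions thus has polylogarithmic degree, and neighbor lists cost $\tilde O(n)$. Its random greedy independent set is a maximal disjoint family, so [YYI] handles $\Lambda$.

For $\mu$, fix a level. Let $J$ be the subgraph of $\Gamma_t$ induced by the small clusters in $V_t^2$. We estimate the size of a vertex cover of $J$ that has at most $110\nu(J)$ vertices.

*Reducing degrees.* We use a standard fractional peeling process (compare [KMNT]). Let $L=\lceil\log_2\sqrt n\rceil$. In round $i=0,\dots,L$, every edge between live vertices gains weight $2^i/|N|$. The *load* of a vertex is the total weight of its edges.

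In each round, draw $2^i\log^3n$ fresh net points and record the live clusters they own. Estimate each vertex's gain from its number of recorded neighbors. A vertex dies when its estimated load reaches 1. Given the earlier samples, the status of a known cluster is computed on demand in time $\tilde O(\sqrt n)$. The samples cost $\tilde O(n^{3/2})$ in total.

By Chernoff bounds, every load $\lambda$ is estimated to within $(\lambda+1)/2$. So dead vertices have load at least $1/3$, and live vertices have load less than 3. A vertex's gain at most doubles from one round to the next, so no load exceeds 9. The total edge weight is therefore at most $18\nu(J)$, and at most $108\nu(J)$ vertices die. The graph of survivors has maximum degree at most $3\sqrt n$.

Take one more sample of size $\tilde O(\sqrt n)$, and query all distances from the survivors it owns. This yields an explicit set $Y\subseteq V$ that contains every point of every survivor, such that each $y\in Y$ is within $t^+$ of only $O(\sqrt n)$ survivors.

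*Matching the survivors.* Give all pairs of points independent random ranks, generated lazily. Represent each edge between survivors by the lexicographically first pair in its cable, and give the edge that pair's rank.

The *candidates* at a survivor $K$ are the pairs $xy$ with $x\in K$, $y\in Y\setminus K$ and $d(x,y)\le t^+$. They can be listed by rank in time $\tilde O(n)$. Run the matching oracle on these lists. When it first reaches a candidate, test whether the candidate represents an edge, and delete it if not. The test costs $c'(y)=c(y)+\tilde O(n)\mathbf 1[y\in N]$, and $\sum_yc'(y)=\tilde O(n|N|)$.

Every candidate is reached from $O(\log n)$ start vertices in expectation. For a true edge, this is the bound of [B]. For a false candidate, apply that bound after adding a pendant edge at $K$ with the candidate's rank. A run is unchanged until it first reaches this edge. (A similar device appears in [MT].)

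Each $y$ is the second point of $\tilde O(\sqrt n)$ candidates. So the expected cost, summed over all start vertices, is $\tilde O(n^{3/2}|N|)$. A uniformly sampled net point therefore costs $\tilde O(n^{3/2})$.

The dead vertices and the matched survivors form the required vertex cover, and we estimate its size by sampling. ∎

**Proof of Theorem 1.** Compute the estimates and apply the first rule that fits.

1. If $\hat\alpha>\kappa^3\hat M$, answer "long".
2. If $\hat\mu>\kappa^2\hat M$, answer "short".
3. If $\hat\chi>\kappa\hat M$, answer "long".
4. Answer "long" if $\hat\Lambda>\frac34\hat M$, and "short" otherwise.

By Lemma 5, a short instance does not stop at rule 1 or rule 3. By Lemma 6, a long instance does not stop at rule 2. If rule 4 is reached, then $\chi\le2\kappa M$, so its answer is correct by Lemmas 8 and 9. Stopping after 100 times the bound on the expected running time leaves success probability above $2/3$. ∎

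## 6. The lower bound

This section has its own notation. It suffices to rule out $n^{5/4-3\beta}$ queries for each fixed $0<\beta<1/12$.

We hide a matching among many useless edges, as in [BRR]. We also reveal extra edges so that absent edges carry no information, an idea used in [ABRR]. Here the useless edges lead mostly to points that have near-duplicates. Moment matching, as in [RRSS] and [MRTV], makes this expensive to detect.

### 6.1 The instances

**Lemma 11.** For integers $J>k\ge1$, there are a *heavy* distribution on $J$ colors and a *light* distribution on $k$ colors, both with full support, such that the equality pattern of any $k$ or fewer independent samples has the same law under both.

*Proof.* Choose distinct positive $q_1,\dots,q_k$ with sum 1, and put $f(x)=\prod_i(1+q_ix)$. Let $g$ be the truncation to degree $k$ of the power series $f(x)(1+\lambda x)^{-(J-k)}$.

For small $\lambda>0$, the polynomial $g$ is close to $f$ and has $k$ distinct negative roots. So $g=\prod_i(1+p_ix)$ with all $p_i>0$. Since $g(x)(1+\lambda x)^{J-k}\equiv f(x)\pmod{x^{k+1}}$, the vectors $(p_1,\dots,p_k,\lambda,\dots,\lambda)$ and $(q_1,\dots,q_k,0,\dots,0)$ agree on all symmetric polynomials of degree at most $k$. These include the sum and all the pattern probabilities. ∎

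Fix a small $\epsilon$ with $1/\epsilon$ an integer. Put $k=2\lceil2/\beta\rceil+2$ and $J=k/\epsilon$, and let $m$ be a large constant. Set
$$N=\lfloor n/m\rfloor,\qquad \Delta=N^{1/4},\qquad \xi=(\log^2N)/\Delta .$$
For $\theta\in\{1,1-\xi\}$, generate an instance as follows.

1. Each point $v$ independently joins a uniform *group* $g(v)\in[N]$. Independently, draw a graph $G\sim G(N,\Delta/N)$ on the groups.
2. Each group $A$ gets an independent uniform spin $\sigma_A\in\{-1,0,1\}$.
3. Given the spins, each pair of groups independently gets a sign $s_{AB}\in\{\pm1\}$, with $\Pr[s_{AB}=1]=(1-\theta\sigma_A\sigma_B)/2$.
4. Given the spins, each group is independently heavy with probability $h_\theta(\sigma_A)$, and light otherwise, where
$$h_\theta(0)=0,\qquad h_\theta(\pm1)=\tfrac12\bigl(1\pm(1-2\epsilon)/\theta\bigr).$$
5. Each point draws an independent color from its group's distribution.

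Points with the same group and color form a *class*, and are at distance $\zeta=1/m$. Points whose groups are joined by an edge of $G$ with sign $+1$ are at distance 1. All other distances are 2. This is a metric, because points of one class have the same distances to all other points.

The function $h_\theta$ is chosen so that
$$\mathbb E\,h_\theta(\sigma)=\tfrac13\quad\text{and}\quad\theta\,\mathbb E[\sigma h_\theta(\sigma)]=\tfrac{1-2\epsilon}3\quad\text{for both values of }\theta.\tag{3}$$

**Lemma 12.** With probability $1-o(1)$, we have $\tau\ge(2-O(\epsilon))JN/3$ if $\theta=1$, and $\tau\le(1+O(\epsilon))JN/3$ if $\theta=1-\xi$.

*Proof.* Call a group *full* if it is heavy, has spin $+1$, and contains all $J$ colors. For large $m$, a heavy group contains all colors with probability at least $1-\epsilon$. By Chernoff bounds over the groups and bounded differences over the points, there are $(1/3+o(1))N$ heavy groups and at least $(1-3\epsilon)N/3$ full ones.

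If $\theta=1$, the classes of full groups are at pairwise distance 2. This gives the first bound.

If $\theta=1-\xi$, two full groups are at distance 1 independently with probability $(\log^2N)/(2N)$. By a union bound, this graph has no independent set of size $N/\log N$. So it has a matching that misses only $o(N)$ full groups. The $2J$ classes of a matched pair lie on a path of unit edges.

There are $O(\epsilon JN)$ other classes, each costing at most 2. Joining the paths and visiting the duplicates costs $O(N)=O(\epsilon JN)$. ∎

By Yao's principle, it remains to show that no deterministic algorithm with $Q=O(N^{5/4-3\beta})$ queries distinguishes the two distributions with constant advantage.

### 6.2 What the algorithm discovers

We give the algorithm a stronger oracle. *Exposing* a point reveals its group, and which exposed points of that group share its color.

A query $uv$ is a *hit* if $g(u)=g(v)$ or $g(u)g(v)\in G$. On a hit we expose both points, and reveal the edge and its sign if the groups differ. Otherwise we report only a miss. We also expose a point, as a separate step, once it has been in $\lfloor N/(4\Delta)\rfloor$ queries. These answers determine the queried distances.

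A group is *known* once it contains an exposed point. A newly discovered edge is a *forest edge* if at least one end was previously unknown. That end becomes a child of the other, with an arbitrary choice if both were unknown. All other discovered edges are *extra*. The forest edges form a rooted forest on the known groups.

Call a transcript *tame* if it has at most $N^{1/4-\beta}$ extra edges and there is a set $R$ of at most $N^{1/4-\beta}$ known groups such that:

- both ends of every extra edge lie in $R$;
- every group with more than $k$ exposed points lies in $R$ or has its parent in $R$.

**Lemma 13.** The transcript is tame with probability $1-o(1)$.

*Proof.* With probability $1-o(1)$, all closed neighborhoods in $G$ have size at most $2\Delta$. Condition on such a $G$, on the transcript so far, and on the groups of all points except one unexposed point $v$. All queries involving $v$ were misses, and each excludes one closed neighborhood. Therefore
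$$g(v)\text{ is uniform on a set of at least }N/2\text{ groups}.\tag{4}$$

So a query with an unexposed point hits with probability at most $4\Delta/N$. There are also only $O(Q\Delta/N)$ forced exposures. By Markov's inequality, with probability $1-o(1)$ at most $K=N^{1/2-2\beta}$ groups become known.

To count extra edges, condition instead on everything except $G$. The first query to a pair of groups finds an edge with probability $\Delta/N$, independently of the past. While at most $K$ groups are known, at most $K^2$ such first queries join two known groups. They find at most $K^2\Delta/N=N^{1/4-4\beta}$ edges in expectation. So with probability $1-o(1)$ there are at most $N^{1/4-2\beta}$ extra edges.

The *load* of a group $B$ is the number of queries that involve an already exposed point of $B$ or of a child of $B$. Each query adds at most 4 to the total load. Let $R$ consist of the ends of extra edges and the groups whose load reaches $N^{1-\beta}$. Then $|R|=O(N^{1/4-2\beta})$.

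Fix a group $B$, and condition on $G$ as in the first paragraph. Call a step a *return* if it exposes a new point of the already known group $B$, it is not a hit on an extra edge, and the loads of $B$ and its parent were below $N^{1-\beta}$ before the step. By (4), the conditional probability of a return is bounded as follows.

- For a forced exposure, it is at most $2/N$.
- For a query between two unexposed points, it is $O(\Delta/N^2)$.
- For a query with exactly one exposed point, it is at most $2/N$. That point must lie in $B$, in its parent, or in a child. Only $O(N^{1-\beta})$ such queries occur while both loads are below the limit.

Along every execution, these conditional probabilities sum to $O(N^{-\beta})$. So $j$ returns occur with probability at most $O(N^{-\beta})^j$.

A step exposes at most two points. If $B$ ends with more than $k$ exposed points and neither it nor its parent is in $R$, there were at least $2/\beta$ returns. This has probability $O(N^{-2})$. A union bound over $B$ finishes the proof. ∎

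### 6.3 Comparing likelihoods

**Lemma 14.** Every tame transcript $\omega$ satisfies $\Pr_{1-\xi}[\omega]\ge(1-o(1))\Pr_1[\omega]$, uniformly in $\omega$.

*Proof.* The probability of $\omega$ is the probability that $(G,g)$ agrees with it, which does not depend on $\theta$, multiplied by
$$L_\theta=\mathbb E_\sigma\Bigl[\prod_{AB\text{ discovered}}\frac{1-\theta s_{AB}\sigma_A\sigma_B}{2}\prod_{A\text{ known}}\psi_A(\sigma_A)\Bigr].$$
Here $\psi_A=h_\theta u_A+(1-h_\theta)u'_A$, where $u_A$ and $u'_A$ are the probabilities of the observed color pattern under the heavy and light distributions. If $A$ has at most $k$ exposed points, Lemma 11 shows that $\psi_A$ is a constant independent of $\theta$.

Let $F$ consist of $R$ and all forest paths between its members. Let $R'$ consist of $R$, its neighbors in $F$, and the vertices of degree at least 3 in $F$. All leaves of $F$ lie in $R$. Hence $|R'|=O(|R|)$, and $F$ splits at $R'$ into $O(|R|)$ paths. By tameness, the interior vertices of these paths have constant $\psi$.

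Fix the spins on $R'$ and average over the other spins.

*Vertices outside $F$.* Each component of the forest outside $F$ is attached to $F$ by at most one edge. Remove its leaves one at a time, working toward that edge. A leaf with constant $\psi$ contributes $\psi/2$, since $\mathbb E\sigma=0$. Only the last vertex $A$ can have nonconstant $\psi_A$, and it is then adjacent to some $B\in R$. It contributes
$$\tfrac12\bigl(\mathbb E\psi_A-s_{AB}\,\sigma_B\,\theta\,\mathbb E[\sigma\psi_A(\sigma)]\bigr).$$
By (3), this does not depend on $\theta$.

*Paths and extra edges.* Since $\mathbb E\sigma^2=2/3$, a path with $\ell$ edges contributes a constant times $1+\theta^\ell c$. Here $c$ does not depend on $\theta$, and $|c|\le(2/3)^{\ell-1}$. For $\theta=1-\xi$ we have
$$1+\theta^\ell c\ge(1-2\xi)(1+c).$$
This is clear for $c\le0$. For $c>0$, use $1-\theta^\ell\le\ell\xi$ and $\ell c\le2$. Extra edges are the case $\ell=1$.

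*Vertices of $R'$.* Changing $\theta$ from 1 to $1-\xi$ multiplies each of $h_\theta$ and $1-h_\theta$ by at least $1-O(\xi/\epsilon)$. The same therefore holds for $\psi_A$.

All factors are nonnegative, and only $O(N^{1/4-\beta})$ of them depend on $\theta$. Averaging over the spins on $R'$ gives
$$L_{1-\xi}\ge\bigl(1-O(\xi N^{1/4-\beta}/\epsilon)\bigr)L_1=(1-o(1))L_1 .\qquad∎$$

**Proof of Theorem 2.** By Lemmas 13 and 14, the two transcript distributions have total variation distance $o(1)$. By Lemma 12, for $\epsilon$ small in terms of $\varepsilon$, a $(2-\varepsilon)$-estimate would distinguish them with constant advantage. ∎
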